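\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\fr}{{}^\frown}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\uhr}{{\restriction}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\pat}{\mathbf{p}}
\newcommand{\up}{^{\uparrow}}
\newcommand{\dn}{_{\downarrow}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\rank}{rank}

\title{The Diamond Principle Can Fail at a\\ Strongly Unfoldable Cardinal}
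\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, relative to three strong cardinals, that $\diamondsuit(\kappa)$ can fail at a strongly unfoldable cardinal $\kappa$. In particular, neither weak compactness nor any degree of indescribability implies the diamond principle, whereas subtlety does by a theorem of Jensen and Kunen. The model is obtained by two applications of a variant of extender-based Radin forcing whose coordinates form a tree.
\end{abstract}

\section{Introduction}

This paper concerns the amount of compactness that is needed to imply a guessing principle. For a regular uncountable $\kappa$, the principle $\diamondsuit(\kappa)$ says that some sequence $\la A_\alpha:\alpha<\kappa\ra$ guesses every $X\subseteq\kappa$, in the sense that $X\cap\alpha=A_\alpha$ for stationarily many $\alpha$. Jensen and Kunen \cite{JK} proved that subtle cardinals carry such a sequence. Whether weak compactness suffices is a long-standing problem. It motivates \cite{BN} and \cite{BNZ1}, and it is the first of the two main problems listed in \cite{BNZ2}. We show that much stronger reflection properties do not suffice.

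\begin{theorem}\label{main}
Assume GCH. Suppose that $\kappa<\Omega$ are strong cardinals and that a proper class of cardinals $\lambda$ are $(\lambda+2)$-strong. Then there is a generic extension in which $\kappa$ is strongly unfoldable and $\diamondsuit(\kappa)$ fails.
\end{theorem}

If $\kappa<\Omega<\delta$ are strong, then the large cardinal hypothesis holds in $V_\delta$. Strongly unfoldable cardinals are totally indescribable \cite{Vil,DH}, which gives the following.

\begin{corollary}
Relative to three strong cardinals, it is consistent that $\diamondsuit(\kappa)$ fails at a cardinal $\kappa$ that is weakly compact and $\Pi^m_n$-indescribable for all $m,n<\omega$.
\end{corollary}

Little room is left between Theorem \ref{main} and the theorem of Jensen and Kunen, since below a subtle cardinal $\delta$ there are stationarily many cardinals that are strongly unfoldable in $V_\delta$ \cite{DH}.

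Earlier work follows two lines. The first concerns diamond sequences supported on the regular cardinals. Woodin showed that a weakly compact cardinal need not carry one. Hauser \cite{Hau} extended this to indescribable cardinals, and D\v{z}amonja and Hamkins \cite{DH} to strongly unfoldable cardinals. These results do not address guessing at singular ordinals. Jensen and Zeman \cite{Zem} showed that the failure of the full principle, even at a Mahlo cardinal, has much greater consistency strength.

The second line starts with Woodin's theorem \cite{Cum} that Radin forcing \cite{Rad} can make $\diamondsuit(\kappa)$ fail at an inaccessible or greatly Mahlo cardinal. Ben-Neria \cite{BN} obtained strong forms of stationary reflection in such a model, and Ben-Neria and Zhang \cite{BNZ1} obtained the absence of amenable $C$-sequences. They also proved that no Radin extension can reach weak compactness. In \cite{BNZ2} they introduced a second method, based on Gitik's overlapping extenders, and showed that all the known models violate an approximating diamond principle that holds at every weakly compact cardinal.

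The arguments of \cite{BNZ2} show what has to be avoided. At a weakly compact cardinal, the sets that escape guessing cannot be well-ordered in a simply definable way, and in a Radin extension the first measure of the sequence provides such a well-order. We use instead a forcing with one extender for each level of a tree. Every node $t$ gives rise to a generic set, and the $\tau$-th extender sees only $t\uhr\tau$. Thus no single extender needs to separate these sets. The forcing is a variant of Merimovich's extender-based Radin forcing \cite{Mer1,Mer2}. Its analysis follows the usual pattern, with an additional argument to handle coordinates that an extender identifies.

The main task is to find a tree with two properties: some of its branches escape all guesses, and every statement about few branches reflects to a level. We build the tree after a first application of the same forcing at $\Omega$. This step uses a form of Woodin's counting argument and an indestructibility theorem of Gitik and Shelah \cite{GS}.

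The paper is arranged as follows.
\begin{enumerate}
\item Section \ref{prelim} defines systems of extenders over a tree and the associated forcing.
\item Section \ref{prikry} proves the Prikry property and its consequences.
\item Section \ref{criteria} isolates a property of a system that makes $\diamondsuit(\kappa)$ fail, and one that makes $\kappa$ strongly unfoldable.
\item Section \ref{construction} constructs a system with both properties and proves Theorem \ref{main}.
\end{enumerate}

\section{Preliminaries}\label{prelim}

We write $q\le p$ when $q$ is the stronger condition. If $t$ is a sequence of length at most $\tau$, then $t\uhr\tau=t$. For a sequence $\vec t=\la t_i\ra_i$ of sequences, $\vec t\uhr\tau$ denotes $\la t_i\uhr\tau\ra_i$.

\subsection{Large cardinals}

A cardinal $\kappa$ is \emph{shrewd} \cite{Rat} if whenever $A\subseteq V_\kappa$ and $V_{\kappa+\alpha}\models\Phi(A,\kappa)$, there are $\bar\kappa,\bar\alpha<\kappa$ with $V_{\bar\kappa+\bar\alpha}\models\Phi(A\cap V_{\bar\kappa},\bar\kappa)$.

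\begin{theorem}[L\"ucke \cite{Luc}]\label{lucke}
A cardinal is strongly unfoldable if and only if it is shrewd.
\end{theorem}

A triple $(Q,\le,\le^*)$ with ${\le^*}\subseteq{\le}$ satisfies the \emph{Prikry condition} if every condition has a $\le^*$-extension deciding any given statement. It is \emph{$\kappa^+$-weakly closed} if $\le^*$-decreasing sequences of length at most $\kappa$ have $\le^*$-lower bounds.

\begin{theorem}[Gitik--Shelah \cite{GS}]\label{gs}
Assume GCH and let $\kappa$ be strong. There is a forcing of size $\kappa$ after which $\kappa$ is strong and remains strong in every extension by a $\kappa^+$-weakly closed forcing with the Prikry condition.
\end{theorem}

\subsection{Systems}

\begin{definition}
A \emph{system} $u$ consists of an inaccessible cardinal $\kappa=\kappa^u$, a \emph{length} $\ell=\ell^u$, a set $T^u$ of sequences, called \emph{nodes}, and a sequence $\la F_\tau,\zeta_\tau:\tau<\ell\ra$ such that:
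\begin{enumerate}
\item $T^u$ is closed under initial segments and the largest length of a node is $\ell$. Nodes of length $\ell$ are \emph{top nodes}.
\item $F_\tau$ is an extender whose ultrapower $j_\tau:V\to M_\tau$ has critical point $\kappa$. The ordinal $\zeta_\tau$ is a strong limit cardinal with $\kappa<\zeta_\tau<j_\tau(\kappa)$ and $V_{\zeta_\tau}\subseteq M_\tau$.
\item The set of nodes of length $\tau+1$ belongs to $V_{\zeta_\tau}$. So does the \emph{restriction} $u\uhr\tau$, which consists of the nodes of length at most $\tau$ and the first $\tau$ pairs $(F_\sigma,\zeta_\sigma)$.
\end{enumerate}
\end{definition}

Being a system can be verified in any $V_\eta$ with $\eta$ a limit ordinal and $u\in V_\eta$. In particular, $u\uhr\tau$ is a system in $M_\tau$, and the ultrafilters and the forcing that we now derive from it are the same in $M_\tau$ as in $V$. Until Section \ref{construction}, $u$ is a fixed system with $\kappa=\kappa^u$ and $\ell=\ell^u$.

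A \emph{coordinate} of $u$ is a pair $x=(t,k)\in T^u\times\kappa^+$. Its length is that of $t$, and it is a \emph{top} coordinate if $t$ is a top node. Two top coordinates with the same node are \emph{twins}.

A \emph{$u$-value} is either a coordinate of $u$, in which case it is \emph{short}, or a sequence of length $\ell+1$ that extends a top node, in which case it is \emph{long}. For a short value $e=(t,k)$ put $\bar e=t$, and for a long value put $\bar e=e$. Given $\tau<\ell$, the coordinate $x=(t,k)$ has the $(u\uhr\tau)$-value
\[
e_\tau(x)=\begin{cases}x&\text{if $t$ has length at most $\tau$,}\\ t\uhr(\tau+1)&\text{otherwise.}\end{cases}
\]
Twins have the same value at every $\tau<\ell$.

\begin{definition}
A \emph{stem} for $u$ is a function $f$ from a set of coordinates into $\kappa\times V_\kappa$ with the following property. Call $f(x)$ the \emph{entry} of $x$, and its first component the \emph{height} of $x$. Then for each $\beta<\kappa$, fewer than $\kappa$ coordinates have height below $\beta$.

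An \emph{$f$-object} is a triple $o=(w,\gamma,\nu)$, where $\gamma<\kappa$ is a strong limit cardinal, $w\in V_\gamma$ is a system, and $\nu$ assigns a $w$-value in $V_\gamma$ to each $x\in\dom f$ of height below $\kappa^w$.
\end{definition}

The coordinates of $j_\tau(f)$ of height below $\kappa$ are exactly those in $j_\tau[\dom f]$. Hence
\[
o_\tau=\big(u\uhr\tau,\ \zeta_\tau,\ \{(j_\tau(x),e_\tau(x)):x\in\dom f\}\big)
\]
is a $j_\tau(f)$-object in $M_\tau$. Let $E_\tau(f)$ consist of the sets $A$ of $f$-objects with $o_\tau\in j_\tau(A)$. This is a $\kappa$-complete ultrafilter. It is \emph{normal}: if $A_a\in E_\tau(f)$ for all $a\in V_\kappa$, then almost every $(w,\gamma,\nu)$ belongs to $A_a$ for all $a\in V_{\kappa^w}$. If $f\subseteq f'$, then restricting $\nu$ to $\dom f$ projects $E_\tau(f')$ to $E_\tau(f)$.

A \emph{lift} of $(w,\gamma,\nu)$ is an injection $\theta$ from $\dom\nu$ into the coordinates of $w$ such that $\theta(x)=\nu(x)$ if $\nu(x)$ is short, and $\theta(x)$ has the node $\nu(x)\uhr\ell^w$ if $\nu(x)$ is long. Put $f_\theta=f\circ\theta^{-1}$. If $f_\theta$ is a stem for $w$, the \emph{trace} of a set $A$ of $f$-objects is
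\[
A_\theta=\{(w',\gamma',\mu): (w',\gamma',\mu)\text{ is an $f_\theta$-object and }(w',\gamma',\mu\circ\theta)\in A\}.
\]

\begin{lemma}\label{trace}
In $M_\tau$ the object $o_\tau$ has a lift. For every lift $\theta$, the function $g=j_\tau(f)_\theta$ is a stem for $u\uhr\tau$, and for $\sigma<\tau$ we have $j_\tau(A)_\theta\in E_\sigma(g)$ if and only if $A\in E_\sigma(f)$.
\end{lemma}
\begin{proof}
Lifts exist because $|\dom f|\le\kappa$ and each node occurs in $\kappa^+$ coordinates. The bijection $x\mapsto\theta(j_\tau(x))$ carries $f$ to $g$ and $A$ to $j_\tau(A)_\theta$, and it preserves $e_\sigma$ for all $\sigma<\tau$.
\end{proof}

\subsection{The forcing}

A \emph{block} for $u$ is a tuple $b=(u,\beta,f,A)$. Here $\beta<\kappa$ is the \emph{floor}, $f$ is a stem all of whose heights are at least $\beta$, and $A$ is a set of $f$-objects $(w,\gamma,\nu)$ with $\kappa^w>\beta$ such that $A\in E_\tau(f)$ for every $\tau<\ell$. We write $(u,\beta,f',A')\le^*(u,\beta,f,A)$ if $f\subseteq f'$ and every object of $A'$ restricts to an object of $A$.

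Let $o=(w,\gamma,\nu)\in A$ and let $\theta$ be a lift of $o$. We call $(o,\theta)$ a \emph{splitting} of $b$ at $w$ if
\[
b\dn=(w,\beta,f_\theta,A_\theta)
\]
is a block for $w$. In that case let $b\up=(u,\gamma,f',A')$, where $A'$ consists of the objects $(w',\gamma',\nu')\in A$ with $\kappa^{w'}>\gamma$, and
\[
f'(x)=\begin{cases}
\big(\gamma,(w,\theta(x),\overline{\nu(x)})\big)&\text{if }x\in\dom\nu,\\
(\max(\delta,\gamma),a)&\text{if }x\notin\dom\nu\text{ and }f(x)=(\delta,a).
\end{cases}
\]
The splitting is suppressed in the notation $b\dn$, $b\up$. By Lemma \ref{trace}, almost every object has a lift, and all of its lifts give splittings.

\begin{definition}
A condition of $\PP(u)$ is a finite sequence $\la b_0,\dots,b_n\ra$ of blocks for systems $w_0,\dots,w_n=u$ such that, for $i<n$, the floor $\beta_{i+1}$ of $b_{i+1}$ is a strong limit cardinal and $w_i\in V_{\beta_{i+1}}$. The \emph{points} of the condition are $w_0,\dots,w_{n-1}$. Direct extension $\le^*$ is defined blockwise. The order $\le$ is generated by direct extensions and by replacing a block $b$ with the pair $b\dn,b\up$ given by a splitting.
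\end{definition}

We often write a condition as $s\fr b$, where $b$ is the last block. Then $s$ is empty or lies in $\PP(w)$ for the last point $w$. Fewer than $\kappa$ many $s$ can precede a given $b$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Every extension of $s\fr b$ can be obtained by extending $s$, splitting the last block finitely many times in succession, and taking a direct extension. If $w$ is any of the points added by these splittings, then the extension lies below $s\fr b\dn\fr b\up$ for a splitting of $b$ at $w$.
\item Below a condition with a point $w$, the forcing is the product of a cone of $\PP(w)$ and the forcing formed by the blocks above $w$.
\item The order $\le^*$ on blocks for $u$ is $\kappa$-closed, and $\PP(u)$ is $(2^\kappa)^+$-c.c.
\end{enumerate}
\end{lemma}
\begin{proof}
Two identities follow directly from the definitions. First, if $b'\le^*b$, then a splitting of $b'$ restricts to a splitting of $b$, with $b'\dn\le^*b\dn$ and $(b')\up\le^*b\up$. Second, suppose that we split $b$ by $((w_1,\gamma_1,\nu_1),\theta_1)$ and then split $b\up$ by $(o_2,\theta_2)$. The same three blocks result from splitting $b$ by $(o_2,\theta_2)$ and then splitting $b\dn$ by
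\[
((w_1,\gamma_1,\nu_1\circ\theta_2^{-1}),\ \theta_1\circ\theta_2^{-1}),
\]
and every splitting of a lower block $b\dn$ arises in this way. So direct extensions can be postponed and splittings can be reordered, which proves (1).

Item (2) holds because blocks are extended independently. For closure, take the union of the stems and intersect the preimages of the sets of objects. Finally, two conditions with the same $s$ and the same last floor are compatible as soon as the union of their last stems is a function. The $\Delta$-system lemma gives the chain condition.
\end{proof}

\subsection{Threads}

Let $\la b_0,\dots,b_n\ra$ be a condition. A coordinate $x$ of $b_{i+1}$ \emph{points to} $y$ if its entry has the form $(\beta_{i+1},(w_i,y,e))$. In this case the condition \emph{assigns} $e$ to $x$ at $w_i$. It also assigns to $x$, at earlier points, whatever it assigns to the coordinate $y$ of $b_i$. Assignments persist under extension.

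Let $G\subseteq\PP(u)$ be generic. The points of the conditions in $G$ are ordered by their cardinals $\kappa^w$. If $w$ is a point or $w=u$, and $x$ is a coordinate of $w$, the \emph{thread} $X^w_x$ is the partial function on the points below $w$ that collects the assignments to $x$. We write $X_x$ for $X^u_x$. Let $\X$ consist of the set of points and the indexed family of all threads. Let $\X\uhr w$ be the corresponding object for the induced generic subset of $\PP(w)$.

\emph{The model that we study is $V[\X]$, not $V[G]$.} It does not record which twins were chosen by the lifts. It is the extension by the complete subalgebra $\mathbb B(u)$ of the completion of $\PP(u)$ generated by $\X$. We call the names and statements of the forcing language of $\mathbb B(u)$ \emph{visible}. Their interpretation depends only on $\X$.

\begin{lemma}\label{generic}
Suppose that $\ell>0$.
\begin{enumerate}
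\item If $s\fr b\in G$ and $w$ is a point above the floor of $b$, then some splitting $((w,\gamma,\nu),\theta)$ of $b$ is \emph{realized}, meaning that $s\fr b\dn\fr b\up\in G$. For $x\in\dom\nu$ we then have $X_x(w)=\overline{\nu(x)}$ and $X_x\cap V_{\kappa^w}=X^w_{\theta(x)}$.
\item The cardinals $\kappa^w$ form a club in $\kappa$, whose limit points correspond to the points of positive length.
\item Let $m$ be a non-top coordinate. Say that $m$ is \emph{short at $w$} if $X_m(w)$ is a sequence of length at most $\ell^w$. Then a final segment of $C_m=\{\kappa^w: m\text{ is short at }w\}$ is a club in $\kappa$.
\item Two top coordinates with different nodes have threads that differ at unboundedly many points. If the nodes have different first terms, the threads differ at all sufficiently large points.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) follows from Lemma \ref{basic}. For (2), note that the objects of a block can be confined above any given bound below its cardinal, and that all of them can be discarded if its system has length $0$. Items (2) and (4) now follow by density, as does the unboundedness of $C_m$. Suppose that $m$ has a long value in a splitting realized at a limit point $w$. Then $\theta(m)$ is a top coordinate of $w$, so by density it has long values at all large points below $w$. Hence $\kappa^w$ is not a limit of $C_m$.
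\end{proof}

\begin{lemma}\label{switch}
Let $r\in\PP(w)$, and let $r\fr c$ and $r\fr\tilde c$ be conditions of $\PP(u)$. Suppose that $c$ and $\tilde c$ differ only in that some coordinates $x$ point to $y_x$ in $c$ and to $\tilde y_x$ in $\tilde c$, and that $r$ forces $X^w_{y_x}=X^w_{\tilde y_x}$ for these $x$. Then the two conditions force the same visible statements.
\end{lemma}
\begin{proof}
Given an extension of $r\fr c$, follow the pointers from each such $x$ down to the first block above $w$, and there replace $y_x$ by $\tilde y_x$. Lifts are injective, so different $x$ lead to different entries. This defines an isomorphism between the two cones, and corresponding generic filters have the same $\X$.
\end{proof}

Note that $r$ forces $X^w_y=X^w_{\tilde y}$ whenever $y$ and $\tilde y$ have the same entry in the last block of $r$ and the same value in each of its objects.

\section{The Prikry property}\label{prikry}

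\begin{lemma}\label{fusion}
For each strong limit $\gamma<\kappa$ and each system $w\in V_\gamma$, let $\D_{w,\gamma}$ be a $\le^*$-dense open set of blocks for $u$ with floor $\gamma$. Every block $b$ has a direct extension $c$ such that $c\up\in\D_{w,\gamma}$ for every splitting $((w,\gamma,\nu),\theta)$ of $c$.
\end{lemma}
\begin{proof}
We enlarge the stem of $b$ by recursion on the strong limits $\gamma$ above its floor. At stage $\gamma$, run through the pairs $(w,e)$, where $w\in V_\gamma$ and $e$ maps the coordinates of height below $\kappa^w$ into $V_\gamma$. There are fewer than $\kappa$ such pairs.

For each pair, form an auxiliary block with floor $\gamma$ from the current stem. Give each $x\in\dom e$ the entry $(\gamma,e(x))$, raise the remaining heights below $\gamma$ to $\gamma$, and allow all objects. Extend this block into $\D_{w,\gamma}$. Add the new coordinates, with their entries, to the current stem, and let $A_{\gamma,w,e}$ be the set of objects of the extension.

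Coordinates added at stage $\gamma$ have height at least $\gamma$. Hence the final function is a stem, and the set of coordinates of height below $\kappa^w$ does not change from stage $\gamma$ on. Let the objects of $c$ be those $(w',\gamma',\nu')$ that restrict to an object of $b$ and to an object of $A_{\gamma,w,e}$ whenever $\gamma<\kappa^{w'}$. By normality $c$ is a block. Each $c\up$ is a direct extension of one of the chosen blocks.
\end{proof}

\begin{lemma}\label{integrate}
Let $r\fr c$ be a condition with $c=(u,\beta,f,A)$, let $\varphi$ be visible, and let $\tau<\ell$. Suppose that for $E_\tau(f)$-almost every $o$ there are a splitting $(o,\theta_o)$ of $c$ and $d_o\le^*c\dn$ with $r\fr d_o\fr c\up\Vdash\varphi$. Then $r\fr c'\Vdash\varphi$ for some $c'\le^*c$.
\end{lemma}
\begin{proof}
Let $\theta$ and $(u\uhr\tau,\beta,g,B)$ be the values at $o_\tau$ of the images under $j_\tau$ of $o\mapsto\theta_o$ and $o\mapsto d_o$. For $x\in\dom f$ put $x^*=\theta(j_\tau(x))$. Then $g(x^*)=f(x)$, and $x^*=x$ if $x$ has length at most $\tau$. So $f'=f\cup g$ is a stem. We define three sets of $f'$-objects, all of which are required to restrict to objects of $A$.

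Let $A^<$ consist of the objects that restrict to an object of $B$ and give the same value to $x$ and $x^*$ for each $x\in\dom f$ in their domain. Then $A^<\in E_\sigma(f')$ for all $\sigma<\tau$. By Lemma \ref{trace} we can shrink $A^<$ in $\omega$ steps, keeping this property, so that for every $o\in A^<$ and every lift of $o$, the trace of $A^<$ is the set of objects of a block.

Let $A^=$ consist of the objects $o'$ such that $d_o$ is defined for the restriction $o$ of $o'$ to $\dom f$, and every lift $\theta'$ of $o'$ has the following properties.
\begin{itemize}
\item The stem $f'_{\theta'}$ and the trace $A^<_{\theta'}$ form a block $d'\le^*d_o$.
\item For each $x$ in the domain of $\theta_o$, the coordinates $\theta'(x)$ and $\theta_o(x)$ have the same entry in $d'$ and the same value in every object of $d'$.
\end{itemize}
All coordinates of $g$ have short values at $\tau$, so every lift of $o_\tau$ returns them to themselves. It follows from the definition of $A^<$ and Lemma \ref{trace} that $A^=\in E_\tau(f')$.

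Let $A^>$ consist of the objects $(w,\gamma,\nu)$ such that, for every lift, the trace of $A^=$ belongs to one of the ultrafilters of $w$. By Lemma \ref{trace}, $A^>\in E_\sigma(f')$ for $\tau<\sigma<\ell$.

Put $c'=(u,\beta,f',A^<\cup A^=\cup A^>)$. Consider a splitting $(o',\theta')$ of $c'$ with $o'\in A^=$. Since $d'\le^*d_o$, the condition $r\fr d'\fr c\up$ formed with $\theta_o$ forces $\varphi$. By Lemma \ref{switch}, so does the condition formed with $\theta'$ in place of $\theta_o$. Therefore
\begin{equation}\label{good}
r\fr d'\fr(c')\up\Vdash\varphi.
\end{equation}

It remains to see that the conditions in \eqref{good} are predense below $r\fr c'$. Write an extension $q$ as in Lemma \ref{basic}(1), and consider the first object used that is not in $A^<$. If there is none, split the last block of $q$ using an object from $A^=$. If it lies in $A^>\setminus A^=$, split the block at its point using an object from the trace of $A^=$. So we may assume that the first such object is some $o'\in A^=$. Shrink the blocks at the point of $o'$ and at the earlier new points into the respective traces of $A^<$. Now reorder the splittings so that $o'$ comes first. The earlier ones become splittings of $d'$, so the resulting condition extends $r\fr d'\fr(c')\up$.
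\end{proof}

\begin{lemma}\label{descent}
Let $\D\subseteq\PP(u)$ be dense. Suppose that:
\begin{enumerate}
\item[(a)] If $r\fr c\in\D$, $r'\le r$ and $c'\le^*c$, then $r'\fr c'\in\D$.
\item[(b)] Call an object \emph{good} for $r\fr c$ if it has a lift giving a splitting of $c$ with $r\fr d\fr c\up\in\D$ for some $d\le^*c\dn$. If the set of good objects lies in one of the ultrafilters, then $r\fr c'\in\D$ for some $c'\le^*c$.
\end{enumerate}
Then for every $s\fr b$ there is $b^*\le^*b$ such that $r\fr b^*\in\D$ for densely many $r\le s$.
\end{lemma}
\begin{proof}
Call a block $c$ \emph{settled} if, for every $r$, we have $r\fr c\in\D$ whenever $r\fr c'\in\D$ for some $c'\le^*c$. By closure and (a), the settled blocks with a given floor are $\le^*$-dense and open. By Lemma \ref{fusion} we may assume that $b$ and all the blocks $b\up$ are settled. Let $c$ range over these blocks, and note that each $c\up$ is again one of them.

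If $r\fr c\notin\D$, then by (b) the objects good for $r\fr c$ are null for every ultrafilter. Fewer than $\kappa$ pairs $(r,c)$ have a given floor. By normality we can remove all these null sets from $b$, obtaining $b^*$.

Given $s'\le s$, choose $q\le s'\fr b^*$ in $\D$ with the fewest points above the floor of $b$. Suppose that there is such a point, and undo the splitting at the last one. We get a block $c$ as above and an $r$ such that $q=r\fr d\fr c'$, with $d\le^*c\dn$ and $c'\le^*c\up$ for a splitting by an object of $b^*$. As $c\up$ is settled, this object is good for $r\fr c$. It was not removed, so $r\fr c\in\D$. Restricting $c$ to the objects of $b^*$ contradicts the choice of $q$. Thus $q=r\fr c'$ with $r\le s'$ and $c'\le^*b$. Since $b$ is settled, $r\fr b^*\in\D$.
\end{proof}

\begin{proposition}\label{prikryprop}
\begin{enumerate}
\item Let $b$ be a block that can follow the point $w$, and let $\la\varphi_i:i<\mu\ra$ be visible statements, where $\mu<\kappa$. There are $b^*\le^*b$ and a visible $\PP(w)$-name $\dot y$ such that $r\fr b^*\Vdash\dot y=\{i:\varphi_i\}$ for all $r\in\PP(w)$.
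\item Every condition has a direct extension deciding any given visible statement.
\item If $w$ is a point and $w'$ is the next point, then $V[\X]$ and $V[\X\uhr w]$ have the same sets of rank below $\kappa^{w'}$. In particular, $\kappa$ is a strong limit cardinal in $V[\X]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma \ref{integrate}, Lemma \ref{descent} applies to the set of conditions deciding $\varphi_i$. By closure there is $b^*\le^*b$ such that, for every $i$, the condition $r\fr b^*$ decides $\varphi_i$ for densely many $r\in\PP(w)$. In the factorization at $w$, the object $\X$ is computed from $\X\uhr w$ and the upper generic. So $\varphi_i$ can be read as a statement of the upper forcing over $V[\X\uhr w]$. The block $b^*$ decides it over the full extension by $\PP(w)$, and hence over $V[\X\uhr w]$. Let $\dot y$ name the set of $i$ for which $b^*$ forces $\varphi_i$ over $V[\X\uhr w]$.

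(2) We use induction on $\kappa$. For a condition with one block, apply Lemmas \ref{integrate} and \ref{descent}. Otherwise use (1) to reduce the statement to a visible statement of $\PP(w)$, where $w$ is the last point.

(3) Let $Y\in V[\X]$ be a subset of an ordinal below $\kappa^{w'}$. By (1) it lies in $V[\X\uhr w'']$ for some point $w''$. If $w''$ is above $w$, then (1) for $\PP(w'')$ gives a smaller such point. So $Y\in V[\X\uhr w]$. As $\kappa^{w'}$ is inaccessible in that model, (3) follows.
\end{proof}

\begin{lemma}\label{capture}
Let $\eta\in V$ be a function into $\kappa$. Let $\dot Y$ be a visible name for a function on the points such that $Y(w)\subseteq V_{\eta(w)}^{V[\X\uhr w]}$.
\begin{enumerate}
\item Every block has a direct extension $c$ for which there is a function $y$ with the following property. For each splitting $(o,\theta)$ of $c$ at $w$, $y(o,\theta)\in V_\kappa$ is a visible $\PP(w)$-name, and $r\fr c\up\Vdash\dot Y(w)=y(o,\theta)$ for all $r\in\PP(w)$.
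\item Suppose it is also forced that $Y(w)\subseteq V$ and $|Y(w)|\le\kappa^w$. Then every block has a direct extension $c$ with a \emph{cover} for $\dot Y$. This is a function $B\in V$ on the objects $o=(w,\gamma,\nu)$ of $c$ such that $|B(o)|\le2^{\kappa^w}$, and $Y(w)\subseteq B(o)$ whenever a splitting $(o,\theta)$ of $c$ is realized.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), combine Lemma \ref{fusion} with Proposition \ref{prikryprop}(1), applied to the statements $\dot a\in\dot Y(w)$ for a set of fewer than $\kappa$ visible $\PP(w)$-names $\dot a$. For (2), apply (1) to an enumeration of $Y(w)$ of length at most $\kappa^w$. Let $B(o)$ collect the possible terms of $y(o,\theta)$ for all $\theta$. There are at most $2^{\kappa^w}$ lifts, and $\PP(w)$ is $(2^{\kappa^w})^+$-c.c.
\end{proof}

\begin{lemma}\label{regular}
If $\cf(\ell)>\kappa$, then $\kappa$ is inaccessible in $V[\X]$.
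\end{lemma}
\begin{proof}
To \emph{add a marker} to a block $c$ means the following. Add a non-top coordinate $m$ that is longer than all non-top coordinates of $c$, with height equal to the floor. Then shrink the set of objects so that, whenever $m$ has a short value, so do all non-top coordinates in the domain of the object. This is possible since $\cf(\ell)>\kappa$.

Let $\dot\xi$ be a visible name for an ordinal below $\kappa$. Write $\varphi(m,\beta)$ for the statement that $\dot\xi<\kappa^w$ for every point $w$ above $\beta$ at which $m$ is short. Let $\D$ consist of the conditions $r\fr c$ that force $\varphi(m,\beta)$, where $\beta$ is the floor of $c$ and $m$ is some non-top coordinate of $c$ of height $\beta$. This set is dense, since we can make the floor exceed $\dot\xi$. It satisfies (a) of Lemma \ref{descent}.

For (b), suppose that $E_\tau$-almost every $o$ is good for $r\fr c$, with witnesses $\theta_o$ and $d_o$. Let $c_1$ result from adding a marker $m$ of length greater than $\tau$. Almost every object of $c_1$ at $\tau$ gives $m$ a long value. For such an object, extend $\theta_o$ by sending $m$ to a coordinate not used in $d_o$. Choose $d\le^*d_o$ with $d\le^*(c_1)\dn$ in which this coordinate has only long values. Then $r\fr d\fr c_1\up$ forces that every point above $\beta$ at which $m$ is short lies above the floor of $c_1\up$. At such a point, the coordinate witnessing $r\fr d_o\fr c\up\in\D$ is short too. So $r\fr d\fr c_1\up\Vdash\varphi(m,\beta)$, and Lemma \ref{integrate} gives (b).

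Now let $s\fr b$ and fewer than $\kappa$ names $\dot\xi_i$ be given. Apply Lemma \ref{descent} to each of them in turn, and then add a marker $m$. The resulting condition forces that all $\xi_i$ are below the first member of $C_m$ above the floor of $b$. Hence $\kappa$ is regular.
\end{proof}

\section{Guessing and reflection in the extension}\label{criteria}

For $\tau<\ell$ and a $\kappa$-sequence $\vec t$ of nodes, let $L_\tau(\vec t\,)$ be the union of all sets of size at most $2^\kappa$ that have the form
\[
j_\tau(B)\big(u\uhr\tau,\ \zeta_\tau,\ \vec t\uhr(\tau+1)\big),\qquad B:V_\kappa\to V_\kappa .
\]
This is the set of guesses available at level $\tau$ from $\vec t$. It has size at most $2^\kappa$, and it depends only on $u\uhr(\tau+1)$ and $\vec t\uhr(\tau+1)$.

\begin{definition}
The system $u$ is \emph{free} if for every $\kappa$-sequence $\vec t$ of nodes there is a top node $t$ such that $t\uhr\tau\notin L_\tau(\vec t\,)$ for all sufficiently large $\tau<\ell$.

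It is \emph{reflecting} if, whenever $\vec t$ is a $\kappa$-sequence of nodes, $a\subseteq V_\kappa$ and $V_\eta\models\psi(u,\vec t,a)$, there are unboundedly many $\sigma<\ell$ such that $V_{\eta'}\models\psi(u\uhr\sigma,\vec t\uhr\sigma,a)$ for some $\eta'<\zeta_\sigma$.
\end{definition}

\begin{proposition}\label{nodiamond}
If $\cf(\ell)>\kappa$ and $u$ is free, then $\diamondsuit(\kappa)$ fails in $V[\X]$.
\end{proposition}
\begin{proof}
As $\kappa$ is inaccessible, $\diamondsuit(\kappa)$ would give a sequence $\la A_\alpha:\alpha<\kappa\ra$ such that every $X\subseteq V_\kappa^V$ satisfies $X\cap V_\alpha=A_\alpha$ for stationarily many $\alpha$. Fix a visible name for a candidate sequence and a condition $s\fr b$.

For a point $w$ of positive length, let $Y(w)$ be the set of top nodes $y$ of $w$ such that $A_{\kappa^w}=X^w_{(y,k)}$ for some $k$. By Lemma \ref{generic}(4) this set has at most one element. Let $Y(w)=\emptyset$ at the other points. We may assume that $b$ has a cover $B$ for $\dot Y$, and that its coordinates are enumerated as $\la(t_i,k_i):i<\kappa\ra$. Each $k_i$ is coded by a subset of $\kappa$. So an object can be reconstructed, almost everywhere and by a single function, from $w$, $\gamma$ and $\la\overline{\nu(t_i,k_i)}:i<\kappa^w\ra$. It follows that $j_\tau(B)(o_\tau)\subseteq L_\tau(\vec t\,)$ for all $\tau$.

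Choose a top node $t$ and $\tau_0>0$ such that $t\uhr\tau\notin L_\tau(\vec t\,)$ for $\tau\ge\tau_0$. Add to $b$ new coordinates $x$ and $m$, with heights equal to the floor, where $x$ has the node $t$ and $m$ has length $\tau_0$. Shrink the set of objects so that whenever $\nu(m)$ is short, we have $\ell^w>0$, the value $\nu(x)$ is long, and $\nu(x)\uhr\ell^w\notin B(o)$ for the restriction $o$ of the object to $b$. This requirement is vacuous at $\tau<\tau_0$, and it holds at $\tau\ge\tau_0$ by the choice of $t$.

By Lemma \ref{generic}(1), the resulting condition forces $X_x\cap V_\alpha\ne A_\alpha$ for all large $\alpha\in C_m$. By Lemma \ref{generic}(3), these $\alpha$ form a club.
\end{proof}

\begin{proposition}\label{shrewd}
If $\cf(\ell)>\kappa$ and $u$ is reflecting, then $\kappa$ is shrewd in $V[\X]$.
\end{proposition}
\begin{proof}
Fix a formula $\Phi$. Call $(s\fr b,y)$ a \emph{presentation over $u$ with ordinal $\alpha$} if there is a visible name $\dot A$ for a subset of $V_\kappa$ such that:
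\begin{itemize}
\item $s\fr b$ forces that $V_{\kappa+\alpha}\models\Phi(\dot A,\kappa)$ holds in $V[\X]$;
\item for every splitting $(o,\theta)$ of $b$ at a system $w$, $y(o,\theta)$ is a visible $\PP(w)$-name, and $r\fr b\up\Vdash\dot A\cap V_{\kappa^w}=y(o,\theta)$ for all $r\in\PP(w)$.
\end{itemize}
Suppose that $s\fr b$ forces the first clause for a given $\dot A$. By Proposition \ref{prikryprop}(3) and Lemma \ref{capture}(1), we may assume that the second holds for some $y$.

Enumerate the coordinates of $b$ without repetition as $\la(t_i,k_i):i<\kappa\ra$. After replacing coordinates by their indices, we can code $s$, $y$, $\la k_i:i<\kappa\ra$ and the floor, entries and objects of $b$ by a set $a\subseteq V_\kappa$. Then $(s\fr b,y)$ is decoded from $(u,\vec t,a)$. Whether a pair is a presentation with ordinal $\alpha$ is computed correctly in any $V_\eta$ that contains the pair and $\alpha$, provided that $\eta=\beth_\eta$. So there are arbitrarily large $\sigma<\ell$ such that the pair decoded from $(u\uhr\sigma,\vec t\uhr\sigma,a)$ is a presentation over $u\uhr\sigma$ with an ordinal below $\zeta_\sigma$, both in $V$ and in $M_\sigma$.

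Take such a $\sigma>0$ so large that the non-top $t_i$ have length below $\sigma$, and distinct top $t_i$ differ below $\sigma$. Then $j_\sigma(t_i,k_i)\mapsto(t_i\uhr\sigma,k_i)$ is a lift of $o_\sigma$. The decoded pair consists of $s\fr j_\sigma(b)\dn$ and the function that $j_\sigma(y)$ induces on the splittings of $j_\sigma(b)\dn$. Here a splitting of a lower block is regarded as a splitting of the original block, as in the proof of Lemma \ref{basic}.

By elementarity there is a splitting $((w,\gamma,\nu),\theta)$ of $b$ with $\ell^w>0$ such that $s\fr b\dn$ and the function induced by $y$ form a presentation over $w$ with an ordinal $\bar\alpha<\gamma$. Let $\dot A'$ witness this, and let $G$ contain $s\fr b\dn\fr b\up$. At each large point $w'$ below $w$, a splitting of $b\dn$ is realized, and so is the corresponding splitting of $b$. Hence $A\cap V_{\kappa^{w'}}$ and $A'\cap V_{\kappa^{w'}}$ are values of the same name. Therefore $A'=A\cap V_{\kappa^w}$.

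The next point lies above $\gamma$, so $V_{\kappa^w+\bar\alpha}$ is the same in $V[\X]$ as in $V[\X\uhr w]$. It satisfies $\Phi(A\cap V_{\kappa^w},\kappa^w)$. Thus a dense set of conditions forces the required reflection.
\end{proof}

\section{Strong unfoldability does not imply the diamond principle}\label{construction}

We assume the hypothesis of Theorem \ref{main}, and produce a generic extension $N$ with a free reflecting system on $\kappa$ of length $\Omega$. By Theorem \ref{gs} we may assume that $\kappa$ is indestructible in the sense stated there. The preparation has size $\kappa$, so it preserves the large cardinals above $\kappa$. We make no further use of GCH.

The system is built in $\Omega$ stages. At each stage we consider every statement that the finished system might satisfy, and append a smaller system satisfying it whenever a suitable one exists. The finished system will itself witness that suitable ones exist. An appended piece depends on the branches for which it was chosen, so it could be used to guess them. To prevent this, each stage begins with a parameter $z$, and each piece must work for almost all $z$. The true value of $z$ is supplied by generic threads at $\Omega$.

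\subsection{The first extension}

\begin{lemma}\label{ultrafilter}
If $\lambda>\kappa$ is $(\lambda+2)$-strong, there is a $\lambda$-complete ultrafilter on ${}^{\kappa^+}\lambda$ that contains
\[
\{z:z(\alpha)\notin F(z\uhr\alpha)\text{ for all }\alpha<\kappa^+\}
\]
for every $\mu<\lambda$ and every $F:{}^{<\kappa^+}\lambda\to[\lambda]^{\le\mu}$.
\end{lemma}
\begin{proof}
Let $j:V\to M$ have critical point $\lambda$, with $V_{\lambda+2}\subseteq M$ and ${}^\lambda M\subseteq M$. Then $|j(\lambda)|>2^\lambda$. There are $2^\lambda$ functions $F$, so we can recursively choose $z(\alpha)<j(\lambda)$ outside all the sets $j(F)(z\uhr\alpha)$. Take the ultrafilter derived from $z$.
\end{proof}

For a system $w$, let $\lambda^w$ be the least $\lambda$ above $\kappa$ and $\rank(w)$ that is $(\lambda+2)$-strong. If $w\in V_\Omega$ then $\lambda^w<\Omega$. Fix a function $w\mapsto\W^w$ on the systems in $V_\Omega$ that chooses an ultrafilter for $\lambda^w$ as in Lemma \ref{ultrafilter}. Put
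\[
\Lambda^w=\{y\fr\la\xi\ra: y\text{ is a top node of }w,\ \xi<\lambda^w\}.
\]

Define a system $u^*$ on $\Omega$ of length $(2^\Omega)^+$ by recursion. Given $u^*\uhr\tau$, let $\lambda_\tau=\lambda^{u^*\uhr\tau}$, and let $\Lambda^{u^*\uhr\tau}$ be the set of nodes of length $\tau+1$. Choose $\zeta_\tau>\lambda_\tau$ with $V_{\zeta_\tau}\prec_{\Sigma_2}V$, and then choose $F_\tau$ using that $\Omega$ is strong. At limit levels take all branches. Let $\W_\tau=j_\tau(w\mapsto\W^w)(u^*\uhr\tau)$. Since $V_{\zeta_\tau}\subseteq M_\tau$, this is a $\lambda_\tau$-complete ultrafilter on ${}^{\kappa^+}\lambda_\tau$ in $V$.

\begin{lemma}\label{correct}
There is $\ell<(2^\Omega)^+$ of cofinality $\Omega^+$ such that $\PP(u^*\uhr\ell)$ forces the following in $V[\X]$: if $a\in V_\Omega$ and $V_\eta\models\psi(a)$ for some $\eta$, then this holds for some $\eta<\Omega$.
\end{lemma}
\begin{proof}
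Otherwise, for each such $\ell$ choose $r_\ell\fr b_\ell$ that forces a counterexample and decides the $\eta$ in it. We may assume that $a$ is given by a visible name $\dot a\in V_\Omega$ for the forcing at the last point of $r_\ell$. By the $\Delta$-system lemma there are $\ell<\ell'$ with the same $r$, $\dot a$, $\psi$ and floor, such that the stems of $b_\ell$ and $b_{\ell'}$ are compatible. Let $c\le^*b_{\ell'}$ contain the stem of $b_\ell$.

By the choice of $\zeta_\ell$, there is $\eta<\zeta_\ell$ such that $r\fr b_\ell$ forces $V_\eta\models\psi(\dot a)$, and this is also true in $M_\ell$. Split $j_\ell(c)$ using $o_\ell$. The coordinates of $b_\ell$ have short values at $\ell$, so the stem of $j_\ell(c)\dn$ includes that of $b_\ell$. Hence these two blocks have a common direct extension.

By elementarity there are a splitting $((w,\gamma,\nu),\theta)$ of $c$, a block $d\le^*c\dn$ and $\eta<\gamma$ such that $r\fr d$ forces $V_\eta\models\psi(\dot a)$ in $V[\X\uhr w]$. By Proposition \ref{prikryprop}(3), $r\fr d\fr c\up$ forces the same in $V[\X]$. This contradicts the choice of $r\fr b_{\ell'}$.
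\end{proof}

Fix such an $\ell$, and from now on let $u=u^*\uhr\ell$. Let $p_0$ be the block for $u$ with floor $\kappa$ and empty stem whose objects are those with $\kappa^w>\kappa$ and $\lambda^w<\gamma$. Let $G\subseteq\PP(u)$ be generic with $p_0\in G$. Put $N=V[\X]$ and $N_\Omega=V_\Omega^N$. We record four properties of $N$.

\begin{enumerate}
\item[(N1)] \emph{$\Omega$ is inaccessible and $N_\Omega\prec_{\Sigma_2}N$.} This follows from Lemmas \ref{regular} and \ref{correct}.

\item[(N2)] \emph{$\kappa$ is strong.} Order the conditions below $p_0$ by comparing their projections to $\mathbb B(u)$, and keep $\le^*$. The resulting forcing produces $N$. It is $\kappa^+$-weakly closed, since all its points lie above $\kappa$, and it satisfies the Prikry condition by Proposition \ref{prikryprop}(2). So Theorem \ref{gs} applies.

\item[(N3)] \emph{$N_\Omega$ and a well-order of it are definable from $\X^-=\la\X\uhr w:w\text{ a point}\ra$ and a parameter in $V$.} Indeed, each element of $N_\Omega$ lies in some $V[\X\uhr w]$, and we can compare least visible names.

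\item[(N4)] For a point $w$, call a subset of ${}^{\kappa^+}\lambda^w$ in $N$ \emph{large} if it includes a member of $\W^w$. \emph{In $N$, the cardinal $\lambda^w$ is inaccessible, the large sets form a $\lambda^w$-complete filter, and the set in Lemma \ref{ultrafilter} is large for every $F\in N$ as there.} This holds because the sets involved lie in $V[\X\uhr w]$, which is an extension of $V$ by a forcing of size less than $\lambda^w$.
\end{enumerate}

\subsection{The system below its top level}

We work in $N$. By recursion on $i<\Omega$ we choose an increasing continuous sequence of points $w_i$ of positive length, and systems $v_i\in N_\Omega$ on $\kappa$, of lengths $\sigma_i$. All choices are made with the well-order of (N3).

A \emph{history of length $i$} is a function $h$ on $\kappa^+\times i$ with $h(\alpha,k)\in\Lambda^{w_k}$. We call $h(\alpha,\cdot)$ its $\alpha$-th \emph{row}. Let $H_i$ be the set of these histories, and write $h\uhr k$ for the restriction to $\kappa^+\times k$.

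A \emph{realization of $H_i$} is a pair $(v,\rho)$, where $v$ is a system on $\kappa$ and $\rho$ maps $\kappa^+\times H_i$ into the top nodes of $v$, such that $\rho(\alpha,h)$ depends only on $\alpha$ and the rows $\beta\le\alpha$ of $h$. A realization $(v',\rho')$ of $H_{i'}$, with $i'\ge i$, \emph{extends} $(v,\rho)$ if $v=v'\uhr\ell^v$ and $\rho(\alpha,h\uhr i)$ is always an initial segment of $\rho'(\alpha,h)$. A chain of realizations has a \emph{limit}, whose top nodes are the unions of the corresponding values of the maps $\rho$.

At the beginning of stage $i$ we have a realization $(v_i,\rho_i)$ of $H_i$. The system $v_0$ has length $0$. For limit $i$ we take the limit of the earlier realizations, and $w_i$ is the limit of the earlier points. For other $i$ we take a point $w_i$ of positive length, above the earlier ones, with $v_i\in V_{\kappa^{w_i}}$.

We need some terminology for stage $i$, in which $z$ ranges over ${}^{\kappa^+}\lambda^{w_i}$.
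\begin{itemize}
\item A \emph{past} is a pair $\pi=(h,n)$, where $h\in H_i$ and $n$ maps $\kappa^+$ into the top nodes of $w_i$. Let $\pi*z\in H_{i+1}$ extend $h$ by $(\alpha,i)\mapsto n(\alpha)\fr\la z(\alpha)\ra$.
\item An \emph{$i$-pattern} is a $\kappa$-sequence $\pat$ each of whose terms is a node of $v_i$ or a pair $(\beta,\pi)$, where $\beta<\kappa^+$ and $\pi$ is a past. It is \emph{below $\alpha$} if all these $\beta$ are less than $\alpha$.
\item If $(v,\rho)$ is a realization of $H_{i+1}$ extending $(v_i,\rho_i)$, then $\pat[\rho,z]$ is the sequence of nodes obtained by replacing each $(\beta,\pi)$ with $\rho(\beta,\pi*z)$.
\item Such a realization is \emph{$z$-free at} $\tau<\ell^v$ if
\[
\rho(\alpha,\pi*z)\uhr\tau\notin L_\tau(\pat[\rho,z])
\]
for all $\alpha<\kappa^+$, all pasts $\pi$ and all $i$-patterns $\pat$ below $\alpha$. Throughout this section $L_\tau$ refers to the systems on $\kappa$.
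\item A \emph{request} is a triple $(\pat,\psi,a)$ consisting of an $i$-pattern, a formula and a set $a\subseteq V_\kappa$. A \emph{solution} of it over $(v,\rho)$ consists of a realization $(v',\rho')$ of $H_{i+1}$ extending $(v,\rho)$ and an ordinal $\eta$, such that the following holds for a large set of $z$:
\begin{equation}\label{solution}
\begin{gathered}
(v',\rho')\text{ is $z$-free at every }\tau\in[\ell^v,\ell^{v'}),\\
\text{and}\quad V_\eta\models\psi(v',\pat[\rho',z],a).
\end{gathered}
\end{equation}
\end{itemize}
Since $H_i$, $v_i$ and $w_i$ have rank below $\lambda^{w_i}$, there are fewer than $\lambda^{w_i}$ pasts, patterns and requests.

Stage $i$ begins by adding one level to $v_i$. The new nodes are
\[
\rho(\alpha,h)=\rho_i(\alpha,h\uhr i)\fr\la h(\alpha,i)\ra\qquad(\alpha<\kappa^+,\ h\in H_{i+1}),
\]
and an extender for the index $\sigma_i$ exists by (N2). To \emph{pad} a realization means to add one level in the same way, appending $0$ to each $\rho(\alpha,h)$. The index of the extender added in this step is a \emph{padding index}.

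We then run through the requests. If the current request has a solution $(v',\rho'),\eta$ in $N_\Omega$ over the current realization, we pass to one and pad it, choosing $\zeta_{\ell^{v'}}>\eta$. Otherwise we do nothing. At limit steps we take the limit and pad it. The outcome is $(v_{i+1},\rho_{i+1})$.

As $\Omega$ is inaccessible, the recursion stays in $N_\Omega$, and $\sup_i\sigma_i=\Omega$. The whole construction is definable from $\X^-$ and a parameter in $V$.

Let $Z_i$ be the set of $z$ that satisfy \eqref{solution} for every solution used at stage $i$ and are such that $(v_{i+1},\rho_{i+1})$ is $z$-free at every $\tau$ with $\sigma_i<\tau<\sigma_{i+1}$.

\begin{lemma}\label{onelevel}
Let $(v,\rho)$ be a realization of $H_{i+1}$ extending $(v_{i+1},\rho_{i+1})$, and let $\sigma_i<\tau<\ell^v$. Then $(v,\rho)$ is $z$-free at $\tau$ for a large set of $z$. Consequently $Z_i$ is large.
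\end{lemma}
\begin{proof}
If $\pat$ is below $\alpha$, then $\pat[\rho,z]$ depends only on $z\uhr\alpha$. Let $F(z\uhr\alpha)$ consist of the last terms of those $t(\sigma_i)\in\Lambda^{w_i}$ for which $t$ is a node in $L_\tau(\pat[\rho,z])$ and $\pat$ is below $\alpha$. The sizes of these sets are bounded below $\lambda^{w_i}$. The term of $\rho(\alpha,\pi*z)\uhr\tau$ at position $\sigma_i$ ends with $z(\alpha)$, so (N4) gives the first assertion.

Each index in $(\sigma_i,\sigma_{i+1})$ is a padding index or is covered by \eqref{solution} for one of the solutions used. There are fewer than $\lambda^{w_i}$ padding indices and solutions, so $Z_i$ is large.
\end{proof}

\subsection{The top level}

We now choose, in $V$, top nodes $s_\alpha$ of $u$ for $\alpha<\kappa^+$. We first describe how they will be used. Put $x_\alpha=(s_\alpha,\alpha)$. Define a history $h^*$ of length $\Omega$ by letting $h^*(\alpha,i)=X_{x_\alpha}(w_i)$ if this value lies in $\Lambda^{w_i}$, and letting $h^*(\alpha,i)$ be the least element of $\Lambda^{w_i}$ otherwise. Write $h^*\uhr(i+1)=\pi_i*z_i$.

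For a history $h$ of length $\Omega$ let
\[
\rho_\Omega(\alpha,h)=\bigcup_{i<\Omega}\rho_i(\alpha,h\uhr i).
\]
Let $v$ be the system of length $\Omega$ that extends all the $v_i$ and whose top nodes are the $\rho_\Omega(\alpha,h)$ for which $h$ agrees with $h^*$ from some stage on. For $h\in H_{i+1}$ let $\rho_i^*(\alpha,h)=\rho_\Omega(\alpha,h')$, where $h'$ extends $h$ and agrees with $h^*$ after stage $i$. Then $(v,\rho_i^*)$ is a realization of $H_{i+1}$ extending $(v_{i+1},\rho_{i+1})$.

\medskip\noindent\emph{The terms $s_\alpha(\tau)$ for $\tau>0$.}
Let $\dot Y$ be a visible name such that $Y(w_i)$ is the singleton of a member of $\W^{w_i}$ included in $Z_i$, and $Y(w)=\emptyset$ at other points. By Lemma \ref{capture}, choose a maximal antichain of conditions $p\le p_0$ whose last blocks have covers $B_p$ for $\dot Y$. It has size at most $2^\Omega$.

Let $0<\tau<\ell$ and $\delta_\tau=\rank(u\uhr\tau)+\Omega^++\omega<\lambda_\tau$. Choose $\la s_\alpha(\tau):\alpha<\kappa^+\ra$ in the intersection of those members of $\W_\tau$ that
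\begin{enumerate}
\item[(i)] belong to $j_\tau(B_p)(o_\tau)$ for some $p$ in the antichain, or
\item[(ii)] have the form $j_\tau(B)(\zeta_\tau,a)$ with $B:V_\Omega\to V_\Omega$ and $a\in V_{\delta_\tau}$.
\end{enumerate}
Here $j_\tau$, $\zeta_\tau$ and $o_\tau$ refer to $u$. There are fewer than $\lambda_\tau$ such sets, so the choice is possible. However the first terms $s_\alpha(0)$ are chosen, (i) and a density argument show that for all large $i$,
\begin{equation}\label{zgood}
h^*(\alpha,i)=X_{x_\alpha}(w_i)\text{ for all }\alpha<\kappa^+,\quad\text{and}\quad z_i\in Z_i.
\end{equation}
Indeed, below any extension of $p$ we can add the $x_\alpha$ to the stem. We can then require of each object with $\ell^w>0$ that the values of the $x_\alpha$ lie in $\Lambda^w$, and that the sequence of their last terms belong to every member of $\W^w$ listed by $B_p$.

\medskip\noindent\emph{The terms $s_\alpha(0)$.}
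These are chosen by recursion on $\alpha$, using the counting argument of Woodin. Suppose that $s_\beta$ has been defined for $\beta<\alpha$. For $k<\Omega$ let $K_\alpha(k)$ be the set of nodes that belong to
\[
L_{\sigma_k}(\pat[\rho_i^*,z])\cup L_{\sigma_{k+1}}(\pat[\rho_i^*,z])
\]
for some $i<k$, some $z\in{}^{\kappa^+}\lambda^{w_i}$ and some $i$-pattern $\pat$ below $\alpha$. This set is defined from $\X^-$ and the threads $X_{x_\beta}$ with $\beta<\alpha$. As $\lambda^{w_i}<\kappa^{w_k}$ for $i<k$, it has size at most $\kappa^{w_k}$.

Let $Y_\alpha(w_k)$ consist of the first terms $y(0)$ of the sequences $y$ such that, for some $t\in K_\alpha(k)$, one of the following holds:
\begin{itemize}
\item $y=t(\sigma_k)\in\Lambda^{w_k}$;
\item $k$ is a limit ordinal, $y$ is a top node of $w_k$, and for some $n$ we have $X^{w_k}_{(y,n)}(w_m)=t(\sigma_m)$ for all large $m<k$.
\end{itemize}
By Lemma \ref{generic}(4) for $w_k$, each $t$ contributes at most two ordinals. So $|Y_\alpha(w_k)|\le\kappa^{w_k}$. Let $Y_\alpha$ be empty at the other points.

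Choose a maximal antichain of conditions $p\le p_0$ with covers $B^\alpha_p$ for $\dot Y_\alpha$. The union of the sets $j_\tau(B^\alpha_p)(o_\tau)$, over all these $p$ and all $\tau<\ell$, has size at most $2^\Omega<\lambda_0$. Choose $s_\alpha(0)<\lambda_0$ outside it. By density, for all large $k$,
\begin{equation}\label{fresh}
\text{the first term of $X_{x_\alpha}(w_k)$ is not in $Y_\alpha(w_k)$.}
\end{equation}

This completes the definition of $v$. Fix $i_0<\Omega$ beyond which \eqref{zgood} and \eqref{fresh} hold for all $\alpha$. We also take $i_0$ so large that, for some condition in $G$ whose last stem contains all the $x_\alpha$, their heights are below $\kappa^{w_{i_0}}$.

\begin{lemma}\label{tail}
Let $i\ge i_0$. For every $z\in{}^{\kappa^+}\lambda^{w_i}$, the realization $(v,\rho_i^*)$ is $z$-free at every $\tau$ with $\sigma_{i+1}<\tau<\Omega$.
\end{lemma}
\begin{proof}
Let $\pat$ be an $i$-pattern below $\alpha$, let $\pi$ be a past, and put $t=\rho_i^*(\alpha,\pi*z)\uhr\tau$. Suppose that $t\in L_\tau(\pat[\rho_i^*,z])$. There are three cases.

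Suppose that $\sigma_k<\tau<\sigma_{k+1}$ for some $k>i$. For each past $\pi'$ at stage $i$, the continuation of $\pi'*z$ along $h^*$ through stage $k$ has the form $\pi''*z_k$ for a past $\pi''$ at stage $k$. This turns $\pat$ into a $k$-pattern below $\alpha$, and shows that $(v_{k+1},\rho_{k+1})$ is not $z_k$-free at $\tau$. That contradicts $z_k\in Z_k$.

Suppose that $\tau=\sigma_{k+1}$ with $k>i$. Then $t\in K_\alpha(k)$ and $t(\sigma_k)=X_{x_\alpha}(w_k)$, contrary to \eqref{fresh}.

Finally, suppose that $\tau=\sigma_k$ for a limit $k>i$. Then $t\in K_\alpha(k)$, and $t(\sigma_m)=X_{x_\alpha}(w_m)$ for $i<m<k$. By Lemma \ref{generic}(1), the part of $X_{x_\alpha}$ below $w_k$ is a thread $X^{w_k}_{(y,n)}$, where $y$ is the top node of $w_k$ that $X_{x_\alpha}(w_k)$ extends. So $y(0)\in Y_\alpha(w_k)$, again contrary to \eqref{fresh}.
\end{proof}

\subsection{Freeness and reflection}

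Let $\vec t\in N$ be a $\kappa$-sequence of nodes of $v$. Choose $i_1\ge i_0$ such that each non-top term of $\vec t$ is a node of $v_{i_1}$, and each top term can be written as $\rho_\Omega(\beta,h)$ with $h$ agreeing with $h^*$ from stage $i_1$ on. Fix such representations. For $i\ge i_1$, let $\pat_i$ be the $i$-pattern that replaces the top term $\rho_\Omega(\beta,h)$ by $(\beta,\pi)$, where $h\uhr(i+1)=\pi*z_i$. Then
\begin{equation}\label{pattern}
\vec t=\pat_i[\rho_i^*,z_i].
\end{equation}

\begin{lemma}\label{homogeneous}
Suppose that $V_\eta\models\psi(v,\vec t,a)$ holds in $N$, where $a\subseteq V_\kappa$. Then there are unboundedly many $i<\Omega$ such that, in $N$,
\[
V_\eta\models\psi(v,\pat_i[\rho_i^*,z],a)\quad\text{for a large set of }z.
\]
\end{lemma}
\begin{proof}
The system $v$ is defined from $\X^-$ and $h^*$, and it is unchanged if $h^*$ is altered at boundedly many stages. The sequence $\vec t$ is defined from $\X^-$, the part of $h^*$ from stage $i_1$ on, and a parameter in $N_\Omega$. This parameter lists the non-top terms and, for each top term, $\beta$ and $h\uhr i_1$. By (N3), both the parameter and $a$ are definable from $\X^-$ and an element of $V$. So the hypothesis is a visible statement $\Psi(\vec x)$ about $\X^-$ and the threads of $\vec x=\la x_\alpha:\alpha<\kappa^+\ra$, evaluated in $V[\X]$.

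Let $q=s\fr b\in G$ force $\Psi(\vec x)$, where $b=(u,\beta,f,A)$. We may assume that every object of $A$ has all the $x_\alpha$ in its domain and gives long values to top coordinates.

A permutation $\chi$ of the top coordinates of $u$ that preserves nodes induces an automorphism of $\PP(u)$, acting on the last block. This automorphism fixes $\X^-$ and the model $V[\X]$, and it permutes the threads of the top coordinates. Hence
\begin{equation}\label{auto}
\chi(q)\Vdash\Psi(\chi(\vec x)).
\end{equation}

For $o=(w,\gamma,\nu)\in A$, let $Z(o)$ be the set of $z\in{}^{\kappa^+}\lambda^w$ for which there is $(w,\gamma,\nu')\in A$ such that $\nu'$ differs from $\nu$ only in the last terms of values of top coordinates, and $\nu'(x_\alpha)$ ends with $z(\alpha)$ for all $\alpha$.

Let $\tau>0$ exceed the lengths of the non-top coordinates of $f$. The set $j_\tau(Z)(o_\tau)$ depends only on $\zeta_\tau$, on $u\uhr\tau$, and on the values $e_\tau(x)$ with the last terms of the long ones deleted. Listing these values along an enumeration of $\dom f$, we see that this set and its complement both have the form (ii). The set contains $\la s_\alpha(\tau):\alpha<\kappa^+\ra$, so its complement is not in $\W_\tau$. Thus $Z(o)\in\W^w$ for $E_\tau(f)$-almost every $o$.

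It is therefore dense below $q$ to have a non-top coordinate $m$ such that $Z(o)\in\W^w$ whenever $o$ is the restriction of an object in which $m$ has a short value. By Lemma \ref{generic}, for club many $i\ge i_1$ a splitting $(o,\theta)$ of $b$ with $Z(o)\in\W^{w_i}$ is realized at $w_i$. Fix such an $i$, write $o=(w_i,\gamma,\nu)$, and let $z\in Z(o)$ be witnessed by $\nu'$.

We claim that densely many conditions below $s\fr b\dn\fr b\up$ lie below $\chi(q)$ for some $\chi$ and force, for all $\alpha$, that
\begin{equation}\label{copy}
X_{\chi(x_\alpha)}(w_i)=\nu'(x_\alpha),\quad\text{and }X_{\chi(x_\alpha)}\text{ agrees with }X_{x_\alpha}\text{ elsewhere}.
\end{equation}
Take an extension $q'$, and let $c_0,\dots,c_n$ be its blocks above $w_i$. For each top coordinate $x\in\dom\nu$ there are top coordinates $x^l$ of $c_l$ such that $x^n=x$, $x^{l+1}$ points to $x^l$, and $x^0$ points to $\theta(x)$. Add to each $c_l$ an unused twin $\tilde x^l$ of $x^l$, using different twins for different $x$. Give $\tilde x^{l+1}$ the entry of $x^{l+1}$ with $x^l$ replaced by $\tilde x^l$, and give $\tilde x^0$ the entry $(\gamma,(w_i,\theta(x),\nu'(x)))$. In every object of $c_l$, give $\tilde x^l$ the same value as $x^l$. This defines a direct extension $q''$ of $q'$.

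Let $\chi$ exchange each such $x$ with $\tilde x^n$. Then $q''$ forces \eqref{copy}. To see that $q''\le\chi(q)$, split $\chi(b)$ by the object $(w_i,\gamma,\nu'\circ\chi^{-1})$ and the lift $\theta\circ\chi^{-1}$. The lower block is again $b\dn$. Then repeat the steps that lead to $q'$, lifting $\tilde x^n$ to $\tilde x^l$ wherever $x$ was lifted to $x^l$, and finish with a direct extension. This proves the claim.

By genericity and \eqref{auto}, $\Psi(\chi(\vec x))$ holds for some $\chi$ satisfying \eqref{copy}. The history read from $\chi(\vec x)$ is $h^*$ with $z_i$ replaced by $z$. It defines the same system $v$, and the sequence of nodes that it defines is $\pat_i[\rho_i^*,z]$. So the conclusion holds for every $z\in Z(o)$.
\end{proof}

\begin{proposition}\label{exists}
In $N$, the system $v$ is free and reflecting.
\end{proposition}
\begin{proof}
Let $\vec t$, $i_1$ and $\pat_i$ be as above. For freeness, take $i=i_1$ and choose $\alpha<\kappa^+$ such that $\pat_i$ is below $\alpha$. By \eqref{pattern} and Lemma \ref{tail}, the top node $t=\rho_i^*(\alpha,\pi_i*z_i)$ satisfies $t\uhr\tau\notin L_\tau(\vec t\,)$ for all $\tau>\sigma_{i+1}$.

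For reflection, suppose that $V_\eta\models\psi(v,\vec t,a)$, and let $i\ge i_1$ be as in Lemma \ref{homogeneous}. Consider the moment of stage $i$ at which the request $(\pat_i,\psi,a)$ is treated. We check that $(v,\rho_i^*)$ and $\eta$ form a solution over the current realization.

The second clause of \eqref{solution} holds for a large set of $z$ by the choice of $i$. For the first clause, note that the current system has length greater than $\sigma_i$. The realization $(v,\rho_i^*)$ is $z$-free on $(\sigma_i,\sigma_{i+1})$ for all $z\in Z_i$. It is $z$-free at $\sigma_{i+1}$ for a large set of $z$ by Lemma \ref{onelevel}, and above $\sigma_{i+1}$ for all $z$ by Lemma \ref{tail}.

The existence of a solution can be verified in a rank initial segment, so it is a $\Sigma_2$ statement with parameters in $N_\Omega$. By (N1) there is a solution in $N_\Omega$. Hence the construction used one, say $(v',\rho')$ with ordinal $\eta'$. Put $\sigma=\ell^{v'}$. Then $v\uhr\sigma=v'$, and the cardinal $\zeta_\sigma$ of $v$ exceeds $\eta'$. By \eqref{pattern} we have $\pat_i[\rho',z_i]=\vec t\uhr\sigma$. Since $z_i\in Z_i$,
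\[
V_{\eta'}\models\psi(v\uhr\sigma,\vec t\uhr\sigma,a).
\]
As $\sigma>\sigma_i$ and $i$ can be taken arbitrarily large, $v$ is reflecting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the generic extension $N$, the system $v$ on $\kappa$ is free and reflecting, and its length $\Omega$ is regular and greater than $\kappa$. Force with $\mathbb B(v)$ over $N$. By Propositions \ref{nodiamond} and \ref{shrewd}, applied in $N$, the cardinal $\kappa$ is shrewd in the extension and $\diamondsuit(\kappa)$ fails there. By Theorem \ref{lucke}, $\kappa$ is strongly unfoldable.
\end{proof}

\section{Questions}

In the final model the threads give $\Omega$ many subsets of $\kappa$, so GCH fails. In contrast, the results of \cite{Hau} and \cite{DH} on the regular cardinals are compatible with GCH.

\begin{question}
Is GCH consistent with the failure of $\diamondsuit(\kappa)$ at a weakly compact cardinal $\kappa$?
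\end{question}

The proof uses strong cardinals above $\kappa$, and its hypothesis is far from the lower bound in \cite{Zem}.

\begin{question}
What is the consistency strength of the failure of $\diamondsuit(\kappa)$ at a strongly unfoldable cardinal?
\end{question}

The sequence constructed by Jensen and Kunen guesses at regular cardinals, and their argument gives no information about singular ones.

\begin{question}
If $\kappa$ is measurable, must there be a diamond sequence on $\kappa$ supported on the singular cardinals?
\end{question}

\end{document}
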